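\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Nod}{\operatorname{Nod}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Movable bend-and-break and sections of Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

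\begin{document}

\begin{abstract}
We show that on any polarized complex variety, a free rational curve of large degree breaks into two free curves as soon as it nearly computes the Fujita invariant. This yields Movable Bend-and-Break for varieties of Fano type and for sections of Fano fibrations over curves of any genus. We then prove the irreducibility part of Geometric Manin's Conjecture for all such fibrations: in every sufficiently positive class, the Manin components correspond bijectively to the homotopy classes of continuous sections.
\end{abstract}

\maketitle

\section{Introduction}

A rational curve which moves enough will break. In general the pieces are obstructed, so they do not determine the family from which they came. The Movable Bend-and-Break conjecture \cite[Conjecture 4.9]{Tan} predicts that a free rational curve of large degree on a Fano variety breaks into two \emph{free} curves. Such a statement allows one to classify families by induction on the degree. It was proved for del Pezzo surfaces in \cite{Tes}, for Fano threefolds in \cite{BLRT}, and for sections of del Pezzo fibrations in \cite{LT1,LT2}.

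In arbitrary dimension, Jovinelly, Lehmann and Riedl \cite{JLR} recently showed how to break off a rational curve carrying almost all the moduli of a family. The remaining piece may still be obstructed. They also showed that the Fujita invariant
\[a(W,L)=\min\{t\mid K_W+tL\text{ is pseudo-effective}\}\]
is computed asymptotically by free rational curves. Our main result proves Movable Bend-and-Break for every family which comes close to computing this invariant. We work over $\CC$.

\begin{theorem}\label{main}
Let $W$ be a smooth projective uniruled variety, let $L$ be a big and semiample $\QQ$-divisor, and set $a=a(W,L)$. There is a constant $c$ with the following property. Suppose $M\subset\Mor(\PP^1,W)$ is an irreducible component whose general member $C$ is free and satisfies
\[L\cdot C\ \geq\ c\,\big(1+(K_W+aL)\cdot C\big).\]
Then the curves in $M$ degenerate to a stable map with two components, both of which are free.
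\end{theorem}

The proof begins with an integrality argument. The curves through a general point form a weighted cone whose degree is a very small rational number. Its denominator forces $M$ to degenerate to a high degree cyclic cover of a bounded curve. We deform this cover until a bubble appears at a general point, keeping enough jets fixed to remain in the closure of $M$.

\subsection{Sections of Fano fibrations}
Let $B$ be a smooth projective curve of genus $g$. A \emph{Fano fibration} is a surjective morphism $\pi:\cX\to B$ from a smooth projective variety whose generic fiber $\cX_\eta$ is geometrically integral and of positive dimension, with $-K_{\cX_\eta}$ big and nef. (We do not need ampleness.) We write $\cX^{sm}$ for the smooth locus of $\pi$, and $\Nef_1(\cX_\eta)$ for the cone of nef curve classes on $\cX$ with degree $0$ on all vertical divisors.

\begin{definition}
A section with normal bundle $N$ is \emph{free} if $H^1(B,N(-D))=0$ for a general divisor $D$ of degree $g+1$. An irreducible component $M\subset\Sec(\cX/B)$ is free if its general member is. It is a \emph{Manin component} if moreover the evaluation map $M\times B\to\cX$ has irreducible general fiber.
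\end{definition}

Thus we discard every family which lifts to a generically finite cover of degree at least $2$.

\begin{theorem}\label{sections}
Let $\pi:\cX\to B$ be a Fano fibration. In all but finitely many free components of $\Sec(\cX/B)$, the sections degenerate to the union of a free section and a free rational curve in a general fiber. The number of free components of degree at most $d$ is bounded by a polynomial in $d$.
\end{theorem}

Geometric Manin's Conjecture \cite{LT19,LRT}, which grew out of a heuristic of Batyrev, predicts the structure of $\Sec(\cX/B)$. Its prediction about non-free components was proved in \cite{LRT}. The next theorem classifies the Manin components.

\begin{theorem}\label{gmc}
Let $\pi:\cX\to B$ be a Fano fibration and let $\alpha_0$ be the numerical class of a section. There is a class $\beta_0\in\Nef_1(\cX_\eta)$ such that for every $\alpha\in\alpha_0+\beta_0+\Nef_1(\cX_\eta)$ the natural map
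\[\left\{\begin{array}{c}\text{Manin components}\\ \text{of class }\alpha\end{array}\right\}\longrightarrow\left\{\begin{array}{c}\text{homotopy classes of continuous sections}\\ \text{of }\cX^{sm}\to B\text{ with numerical class }\alpha\end{array}\right\}\]
is a bijection. When these sets are nonempty, their size does not depend on $\alpha$.
\end{theorem}

\begin{corollary}\label{constant}
Let $X$ be a smooth Fano variety and let $B$ be any smooth projective curve. Every sufficiently positive integral curve class is represented by exactly $|\mathrm{Br}(X)|$ Manin components of $\Mor(B,X)$.
\end{corollary}

We do not address the further prediction that the higher homology of these components stabilizes, and our constants are not effective.

\subsection{Beyond Fano varieties}
Recall that $W$ is of Fano type if $-(K_W+\Delta)$ is ample for some klt pair $(W,\Delta)$.

\begin{theorem}\label{fanotype}
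Let $W$ be a smooth projective variety of Fano type. In all but finitely many free components of $\Mor(\PP^1,W)$, the curves break into two free curves.
\end{theorem}

Batyrev's heuristic counts a component $M$ with weight $q^{\dim M}$. For every polarization, the resulting sum over free components has the shape predicted by Batyrev and Manin.

\begin{theorem}\label{count}
Let $W,L,a$ be as in Theorem \ref{main}. There is an integer $t\geq0$ such that for every sufficiently large $q$,
\[\sum_{M\text{ free},\ L\cdot C\leq d}q^{\dim M}\ \asymp\ q^{ad}d^{\,t}\qquad\text{as }d\to\infty.\]
\end{theorem}

Our proofs use two recent preprints, by Xu \cite{Xu} and by Hu and Wu \cite{HW}. The statements we need are in Theorem \ref{known}.

\section{Preliminaries}

We use the standard properties of free curves \cite[II.3, II.7]{Kol}. A rational curve through a very general point is free. A general free curve avoids a given subset of codimension $2$. A tree of free curves is unobstructed, and any set of its nodes can be smoothed. We will also use the following fact about a space $T$ of sections of a vector bundle on $\PP^1$:
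\begin{equation}\label{gg}
\text{if $T$ generates a subsheaf $E$ of rank $\ell$, then }\deg E\geq\dim T-\ell.
\end{equation}

\subsection{Birational geometry}

\begin{theorem}\label{known}
\begin{enumerate}
\item \cite[Theorem 1.3]{HL} Let $Y$ range over smooth projective varieties of dimension at most $n$, $D$ over reduced SNC divisors, and $L$ over big and nef Cartier divisors. The numbers $\inf\{t\geq0\mid K_Y+\frac12D+tL\text{ is pseudo-effective}\}$ have no positive accumulation point.
\item \cite{HJ} If $W$ is smooth and uniruled and $L$ is big and semiample, the subvarieties $Y$ with $a(Y,L)>a(W,L)$ lie in a proper closed subset.
\item \cite[Theorem 1.1]{Fuj} For a projective log canonical pair $(\cY,\Delta)$ surjecting onto $\PP^1$, the direct images of the Cartier multiples of $K_{\cY/\PP^1}+\Delta$ are weakly positive. In particular, this divisor is $\QQ$-effective if it is big on the general fiber.
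\item \cite[Theorem 1.1]{Xu} The smooth locus of a klt Fano variety contains a free rational curve.
\item \cite[Theorem 1.1]{HW} If $X$ is smooth, projective and rationally connected, then rational curves generate $H_2(X,\mathbb Z)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{avoid}
Let $Y$ be smooth and projective of positive dimension, $D$ a reduced SNC divisor, $L$ big and semiample, and $a>0$ rational. Suppose $K_Y+aL$ is pseudo-effective and $K_Y+\frac12D+aL$ is not big. Then $Y\setminus D$ contains a free rational curve of degree $0$ against $K_Y+aL$.
\end{lemma}

\begin{proof}
Choose $H\sim_\QQ aL$ so that $(Y,\frac12D+H)$ is klt. By \cite{BCHM} this pair has a good minimal model $Y_1$, with Iitaka fibration $Y_1\to S$ of positive relative dimension. On a general fiber, $K+H\equiv-\frac12D$ is pseudo-effective. Thus the transform of $D$ does not dominate $S$, and $K\equiv-H$ is not pseudo-effective on this fiber.

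A $K$-MMP over $S$ therefore ends with a Mori fiber space $Y_2$. By Theorem \ref{known}(4), the smooth locus of its general fiber contains a free rational curve. A general deformation avoids $D$ and the codimension $2$ locus where $Y_2\dashrightarrow Y$ is not an open immersion. Its transform on $Y$ is the desired curve.
\end{proof}

\subsection{The monoid of components}\label{monoid}
Let $W$ be defined over a countable algebraically closed field $k_0\subset\CC$, and let $x\in W$ be generic over $k_0$. Let $\cR$ be the set of irreducible components of the space of maps $(\PP^1,\infty)\to(W,x)$, including the constant map.

If we attach several such curves to a contracted component carrying the marked point, we get a smooth point of the space of stable maps through $x$. Smoothing it makes $\cR$ a commutative monoid; compare \cite{LT19}. The group $\operatorname{Aut}(\CC/k_0(x))$ acts on $\cR$, and its nonzero orbits are the free components of $\Mor(\PP^1,W)$. We say that a free component \emph{breaks} if it satisfies the conclusion of Theorem \ref{main}. In that case every element of its orbit is a sum of two nonzero elements.

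\section{Patching limits}

Fix a free component $M\subset\Mor(\PP^1,W)$ and set $n=\dim W$. In this section we show that the bubbles of a degenerate curve which moves in a dominant family can be smoothed independently, even if they are obstructed. The method is a form of the gluing of sprays \cite{For}.

The \emph{graph space} parameterizes genus $0$ stable maps to $\PP^1\times W$ of degree $1$ over $\PP^1$. Such a map consists of a \emph{main component} $\PP^1\to W$ and finitely many \emph{bubbles}, which are trees attached over points of $\PP^1$. Let $\overline M$ be the closure of $M$ in the graph space. A \emph{limit of $M$} is the main component of a member of $\overline M$.

Compactness of $\overline M$ gives the following property.
\begin{enumerate}
\item[($*$)] If limits of $M$ converge in the graph space to a stable map with main component $f$, then $f$ is a limit of $M$. If this stable map has a bubble over $s$, then so does some member of $\overline M$ with main component $f$.
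\end{enumerate}
In particular, the limits of a given class form a Zariski closed set.

\begin{proposition}\label{saturate}
Let $\{f_u\}_{u\in Z}$ be a family of limits of $M$ over a smooth variety, such that $u\mapsto f_u(z)$ is dominant for general $z$. Let $u_0\in Z$ be general and let $g_\kappa$ be a holomorphic family of maps with $g_0=f_{u_0}$. Suppose that near each point of $\PP^1$ we can write
\[g_\kappa(z)=f_{u(z,\kappa)}(z)\]
with $u$ holomorphic and $u(z,0)=u_0$. Then $g_\kappa$ is a limit of $M$ for small $\kappa$.
\end{proposition}

\begin{proposition}\label{criterion}
Consider the points of $W$ at which some member of $\overline M$ has a bubble attached to a nonconstant main component. If these points are Zariski dense, then $M$ breaks.
\end{proposition}

Both results come from one construction. Suppose that a smooth variety $Z$ parameterizes members of $\overline M$, and that evaluating the main component at a general point of $\PP^1$ gives a dominant map $Z\to W$. Through the geometric generic member choose a curve in $\overline M$ which meets the free locus of $M$. Normalize it and spread it out. Near a general point of $Z$ we obtain a holomorphic family
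\[p:\mathcal C\to P=P_0\times\{|t|<1\}\]
of members of $\overline M$. Here $P_0\subset Z$ is a coordinate ball centered at that point, and the fibers with $t\ne0$ are free members of $M$.

Write $z:\mathcal C\to\PP^1$ for the projection and $F(p,z)$ for the main components. Choose a linear subspace $\CC^n$ of directions in $P_0$ such that $v\mapsto F(v,z)$ is \'etale at $0$ for general $z$. Let $S\subset\PP^1$ be the finite set where \'etaleness fails or $\mathcal C_0$ has a bubble. Take small disjoint discs $D_s$ around the points $s\in S$, and a point $z_0$ outside them.

\begin{lemma}\label{patch}
Let $p_s(z,\kappa)\in P$ and $y(\kappa)\in W$ be holomorphic germs at $(s,0)$ and at $0$, with $p_s(z,0)=0$ and $y(0)=F(0,z_0)$. After shrinking the discs, there is a unique deformation of $\mathcal C_0$ with parameter $\kappa$ whose value at $z_0$ is $y(\kappa)$ and whose part over $D_s$ has the form
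\begin{equation}\label{slice}
\{c\in\mathcal C\mid p(c)=p_s(z(c),\kappa)+v_s(z(c),\kappa)\},
\end{equation}
where $v_s$ is holomorphic, takes values in $\CC^n$, and vanishes for $\kappa=0$. All members of this deformation lie in $\overline M$.
\end{lemma}

\begin{proof}
Let $U\subset\PP^1$ be the complement of slightly smaller closed discs. Over each annulus $U\cap D_s$, the map
\[(z,v,\kappa)\mapsto\big(z,F(p_s(z,\kappa)+v,z),\kappa\big)\]
is biholomorphic near $v=\kappa=0$. Use it to glue $D_s\times\CC^n\times\{\kappa\}$ to $U\times W\times\{\kappa\}$. We obtain the germ of a complex manifold along a copy of $\PP^1$.

The vectors $\partial F/\partial v_i$ trivialize the normal bundle of this curve inside $\{\kappa=0\}$, so its full normal bundle is trivial. By Kodaira's theorem \cite{Kod}, its deformations foliate a neighborhood. The leaf through $(z_0,y(\kappa),\kappa)$ gives the functions $v_s$ and a compatible map on $U$. This also proves uniqueness.

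For $\kappa=0$ the equations \eqref{slice} are the coordinates of $P$, which form a regular sequence on $\mathcal C$. So our family of curves is flat, and hence is a family of stable maps.

Finally, add a parameter $\lambda\in P$. Replace $p_s$ by $p_s+\lambda$, and extend $y$ so that $y(0,\lambda)=F(\lambda,z_0)$. By uniqueness, the enlarged family restricts to $\mathcal C$ along $\kappa=0$. It therefore contains a free member of $M$, at which the graph space is smooth. Its base is a connected manifold, so the whole family lies in $\overline M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{saturate}]
After a generically finite base change, the family lifts to $\overline M$. Apply Lemma \ref{patch} with $p_s=(u(z,\kappa),0)$ and $y(\kappa)=g_\kappa(z_0)$. By uniqueness $v_s=0$, and the main component is $g_\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
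In the closure of $M$ in $\overline{\mathcal M}_{0,0}(W)$, consider the irreducible families of constant dual graph which have a node that dominates $W$ and separates two nonconstant subcurves. Choose one with the fewest nodes. Let $C_0$ be the maximal connected contracted subset containing that node, and let $C_1,\dots,C_k$ be the adjacent components. Then $k\geq2$, and each $C_i$ is free.

Suppose $C_1$ has a second node. Let $Z$ be the family obtained by parameterizing $C_1$ in all possible ways, so that it becomes the main component. Let $s_*\in S$ be the point where it meets $C_0$. Apply Lemma \ref{patch} with $\kappa=(\lambda,t)\in P$ and
\[p_{s_*}=(\lambda,0),\qquad p_s=(\lambda,t)\ \text{ for }s\neq s_*,\qquad y=F((\lambda,0),z_0).\]
For $t\neq0$ the resulting curve has a single bubble. It is the corresponding bubble of $\mathcal C_{(\lambda',0)}$, where $\lambda'$ depends holomorphically on $(\lambda,t)$ and equals $\lambda$ when $t=0$. Its attaching point therefore still dominates $W$. This contradicts minimality.

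So the curve is the union of $C_0$ and the free curves $C_i$. Smooth all nodes except the one on $C_1$.
\end{proof}

\section{Multiple covers}

Let $W,L,a$ be as in Theorem \ref{main}; the number $a$ is positive and rational \cite{BCHM}. After rescaling, we may assume that $L$ is the pullback of $\OO(1)$ under a birational morphism $W\to X\subset\PP^N$. We keep this assumption through the proof of Theorem \ref{main}. The goal of this section is the following result.

\begin{proposition}\label{covers}
For every $0<\epsilon<a/4$ and $k_1\geq1$ there is a $k_2$ with the following property. Let $M$ be a free component with $d=L\cdot C\geq k_2$ and $(K_W+aL)\cdot C\leq\epsilon d$. Then there are an integer $m$ with $k:=d/m\in[k_1,k_2]$ and a smooth subvariety $V_0\subset\Mor(\PP^1,W)$ of maps $R$ such that:
\begin{enumerate}
\item $R\mapsto R(0)$ is dominant, and $L\cdot R\leq k$;
\item $\dim V_0\geq n+(a-4\epsilon)k$;
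\item $R\circ\phi$ is a limit of $M$ for every nonconstant polynomial $\phi$ of degree at most $m$.
\end{enumerate}
\end{proposition}

Let $\Lambda$ denote the von Mangoldt function.

\begin{lemma}\label{weights}
Let $\mathbb G_m$ act on an affine space with positive weights $w_1\leq w_2\leq\cdots$. If $Z$ is a closed invariant subvariety of dimension $D$, then
\[\sum_m\Lambda(m)\dim Z^{\mu_m}\ \geq\ \log(w_1\cdots w_D)-\log\deg Z.\]
\end{lemma}

\begin{proof}
Let $e(Z)>0$ be the value at $t=1$ of $(1-t)^D$ times the weighted Hilbert series of $Z$. Pass to the initial ideal for a term order refining the ordinary degree. Its $D$-dimensional components are coordinate subspaces, of total multiplicity $\deg Z$. Hence $e(Z)\leq\deg Z/(w_1\cdots w_D)$.

For a nonzero homogeneous function of weight $j$ with divisor $\sum n_iZ_i$, we have $j\,e(Z)=\sum n_ie(Z_i)$. The greatest common divisor of these weights is the order $m(Z)$ of the generic stabilizer. By induction, $e(Z)$ is an integer combination of numbers $1/\prod m(Z_i)$, taken over invariant flags $Z=Z_D\supset\dots\supset Z_1$ with $\dim Z_i=i$.

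If a prime power $p^j$ divides $m(Z_i)$, then $i\leq\dim Z^{\mu_{p^j}}$. So the logarithm of the denominator of $e(Z)$ is at most the left-hand side of the inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{covers}]
All implied constants depend only on $(W,L)$. Set $D=-K_W\cdot C$, so that $(a-\epsilon)d\leq D\leq ad$. Let $\widehat X$ be the affine cone over $X$. Let $\cZ\subset\CC[z]_{\leq d}^{N+1}$ be the closure of the set of polynomial vectors which represent general members of $M$. It has dimension $D+n+1$, and evaluation at $0$ maps it dominantly to $\widehat X$.

The graph space maps to the projective space of polynomial vectors by replacing each bubble with a base point of multiplicity equal to its degree \cite{Giv}. So every nonzero element of $\cZ$ comes from a member of $\overline M$.

Let $\mathbb G_m$ act by scaling $z$. The $\mu_m$-fixed points have the form $r(z^m)$. Let $\delta_m+n+1$ be the largest dimension of a component of $\cZ^{\mu_m}$ which dominates $\widehat X$.

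\textbf{Step 1:} We show that
\begin{equation}\label{lower}
\sum_{m\leq d}\Lambda(m)\delta_m\geq D\log d-O(d).
\end{equation}
Fix a very ample divisor on $W$. Since $L$ is big, its degree on $C$ is $O(d)$. Embed $W$ in a product of two projective spaces using $L$ and this divisor. Pairs of polynomial vectors which map to $W$ are defined by equations of bounded degree in $O(d)$ variables. The variety $\cZ$ is the closure of a linear projection of one irreducible component of this set. By B\'ezout, $\log\deg\cZ=O(d)$.

Now apply Lemma \ref{weights} to a component of a general fiber of $\cZ\to\widehat X$. The weights are $1,\dots,d$, each repeated $N+1$ times, so $\log(w_1\cdots w_D)\geq D\log d-O(d)$. This gives \eqref{lower}.

\textbf{Step 2:} We show that $\delta_m\leq D/m$. Let $\cV$ be a component computing $\delta_m$, and let $T$ be its tangent space at a general point. Then $T$ consists of vectors of polynomials in $z^m$, and it generates a subsheaf $E_0\subset\OO(d)^{N+1}$ of rank $n+1$. This subsheaf is a pullback under $z\mapsto z^m$, so $\deg E_0\geq m\delta_m$ by \eqref{gg}.

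Near our point, extend the inclusion of $\cV$ to a holomorphic map $\cV\times\{|t|<1\}\to\cZ$ which sends $t\ne0$ to general members of $M$. Differentiating, we deform $T$ to spaces $T_t$ which generate subsheaves $E_t$. For $t\neq0$, the sheaf $E_t$ has full rank in an extension of $f^*T_W$ by $\OO$, where $f\in M$. So $\deg E_t\leq D$.

On the other hand, $\deg E_t$ equals $(n+1)d$ minus the degree of the common factor of the $(n+1)$-minors of $T_t$, formed using $n+1$ general coordinates. The degree of this factor can only increase at $t=0$. Hence $\deg E_0\leq D$.

\textbf{Step 3:} By Mertens' estimate $\sum_{m\leq x}\Lambda(m)/m=\log x+O(1)$ and \eqref{lower},
\[\sum_{m\leq d}\Lambda(m)\,(D/m-\delta_m)=O(d).\]
All terms are nonnegative by Step 2. If $\epsilon\log(k_2/k_1)$ is large enough, there is therefore an $m\in[d/k_2,d/k_1]$ with
\[\delta_m\geq(D-\epsilon d)/m\geq(a-2\epsilon)k.\]

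For this $m$, a general $r(z^m)\in\cV$ defines a map $[r]:\PP^1\to X$. It lifts to a map $R:\PP^1\to W$ of some degree $d'\leq k$, and $R(z^m)$ is a limit of $M$. Let $V_0$ be a smooth, dense, scaling-invariant subvariety of this family of maps. It satisfies (1), and hence
\[\dim V_0-n\leq-K_W\cdot R\leq ad'.\]

The vector $r$ is determined by $R$ and the common factor of its coordinates, which has degree at most $k-d'$. At a root of multiplicity $j$ there is a bubble of degree $j$. So the image of that root in $X$ lies on a rational curve of degree at most $j$. Free curves have degree at least $2/a$, so the rational curves of smaller degree lie in a proper closed subset of $X$, which does not contain the image of $R(0)$. Thus, given $R$, all roots outside a fixed finite set have multiplicity at least $2/a$. We conclude that
\[\dim V_0-n\geq(a-2\epsilon)k-\tfrac a2(k-d').\]
The last two inequalities imply (2).

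\textbf{Step 4:} Let $R\in V_0$ be general and let $\phi$ be a polynomial of degree $m$ close to $z^m$. Near any point other than $0$, including $\infty$, we have $R(\phi(z))=R(\lambda(z)z^m)$, where $\lambda=\phi/z^m$ is holomorphic and close to $1$. Near $0$, evaluation on $V_0$ is a submersion. So Proposition \ref{saturate}, applied to the family $\{R(z^m)\}$, shows that $R\circ\phi$ is a limit. Property ($*$) extends this to all $R$ and $\phi$ in (3).
\end{proof}

\section{Creating a bubble}

We next show that a cyclic cover of large degree can be deformed, with certain jets fixed, until it acquires a prescribed bubble. We use maps of the form $\sigma_{u(z)}(z^m)$, as in the Riemann--Hilbert method for holomorphic discs \cite{For}.

Let $\pi:\cY\to\PP^1$ be a morphism from a smooth projective variety, smooth over $0$ and of relative dimension $\ell$. Let $A$ be an effective divisor on $\PP^1$ whose support avoids $0$, and set $A'=A+[\infty]$. Let $\sigma$ be a section such that $N_\sigma(-A')$ is globally generated. Let $V=\{\sigma_u\}$ be the manifold of all sections with this property which agree with $\sigma$ on $A'$.

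\begin{proposition}\label{wall}
Let $\gamma:\PP^1\to\cY_0$ be free. Suppose there is a continuous map $u:S^1\times[0,\infty]\to V$ with
\begin{equation}\label{lift}
u(z,0)=\sigma,\qquad \sigma_{u(z,t)}(0)=\gamma(tz).
\end{equation}
For $m\gg0$, consider the scheme of maps $f:\PP^1\to\cY$ such that $\pi\circ f=z^m$ and $f=\sigma(z^m)$ on the preimage of $A$. Some irreducible component through $\sigma(z^m)$ has the following property. For every $\gamma'$ near $\gamma$, its closure contains a stable map whose only bubble is $\gamma'$, attached at $\gamma'(\infty)$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} We make the data holomorphic. Let $\widehat V\supset V$ be a neighborhood in the space of sections which agree with $\sigma$ on $A$. If $k$ is the multiplicity of $\infty$ in $A$, then in fiber coordinates near $\sigma(\infty)$ we have
\[\sigma_u(w)=\sigma(w)+w^{-k}\Big(c(u)+\sum_{j\geq1}c_j(u)w^{-j}\Big).\]
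Since $H^1(N(-A'-[0]))=0$, the map $u\mapsto(\sigma_u(0),c(u))$ is a submersion along $V=\{c=0\}$. Let $\Gamma(\,\cdot\,,\xi,w)$ be the universal deformation of $\gamma$ in the fibers $\cY_w$, with $\xi$ in a ball. It is submersive in $\xi$ because $\gamma$ is free.

The map $u$ is a section of a real-analytic submersion over the cylinder. Embed the total space in a Euclidean space, approximate, and retract fiberwise. In this way we make $u$ real-analytic while preserving \eqref{lift}. It then extends holomorphically to $(z,t)$ in the product of an annulus and a connected Stein neighborhood of $[0,\infty]\subset\PP^1$.

A section of a holomorphic submersion over a closed analytic subset of a Stein manifold extends to a neighborhood \cite[Section 3.4]{For}. We use this twice. For small $y=(\xi,c)$ and small $w$, we obtain holomorphic maps $U(z,t,y)\in\widehat V$ and $\Theta(z,t,y,w)$ with
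\begin{gather*}
U(z,t,0)=u(z,t),\qquad\sigma_U(0)=\Gamma(tz,\xi,0),\qquad c(U)=c,\\
\sigma_U(w)=\Gamma(tz,\Theta,w),\qquad\Theta=\xi+\sum_{j\geq1}\Theta_j(z,t,y)w^j.
\end{gather*}
In the second extension we also prescribe $\Theta$ on $\{t=0,\ y=0\}$, making it independent of $z$ there.

\textbf{Step 2:} Fix $\varrho>1$ close to $1$. Let $\mathcal B$ be the Banach algebra of Laurent series $\sum b_iz^i$ with norm $\sum|b_i|\varrho^{|i|}$. Let $P_-$ and $P_+$ be the projections to the negative and positive powers. For $i\geq0$, the operators $b\mapsto P_-(z^ib)$ and $b\mapsto P_+(z^{-i}b)$ have norm at most $\varrho^{-i}$.

Given a small constant $\xi_0$, consider the equations
\begin{equation}\label{fixed}
\xi=\xi_0-\sum_{j\geq1}P_-\big(z^{jm}\Theta_j(z,t,y)\big),\qquad
c=-\sum_{j\geq1}P_+\big(z^{-jm}c_j(U(z,t,y))\big)
\end{equation}
for a vector $y=(\xi,c)$ with entries in $\mathcal B$. By Cauchy's estimates, $\Theta_j$ and $c_j(U)$ define holomorphic maps of norm $e^{O(j)}$ on a fixed small ball, uniformly for $t$ near $[0,\infty]$. So both sums are holomorphic in $y$ and have norm $O(\varrho^{-m})$. For large $m$ the contraction principle gives a unique small solution, holomorphic in $(t,\xi_0)$. At $t=0$, $\xi_0=0$ the solution is $y=0$.

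\textbf{Step 3:} On the annulus $\varrho^{-1}<|z|<\varrho$ define
\[f(z)=\sigma_{U(z,t,y(z))}(z^m).\]
For large $m$ this annulus contains the preimages of the finite points of $A$, and $f$ agrees with $\sigma(z^m)$ there to the required order.

For $|z|>\varrho^{1/2}$, the second equation in \eqref{fixed} says that $z^{km}(f-\sigma(z^m))$ contains no positive powers of $z$. So $f$ extends over $\infty$ with the required jet.

For $|z|<\varrho^{-1/2}$, the first equation says that $\theta(z)=\Theta(z,t,y(z),z^m)$ contains no negative powers. So $\theta$ extends over the inner disc, where it is uniformly close to $\xi_0$ by the maximum principle. We extend $f$ by the formula $\Gamma(tz,\theta(z),z^m)$.

We have constructed a holomorphic family over a connected manifold, containing $\sigma(z^m)$. It lies in a single irreducible component. As $t\to\infty$ it acquires the single bubble $\Gamma(\,\cdot\,,\theta(0),0)$. Finally, $\theta(0)$ covers a neighborhood of $0$ as $\xi_0$ varies.
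\end{proof}

\begin{lemma}\label{lifting}
Let $V\to Y^\circ$ be a smooth surjective morphism of smooth varieties with irreducible general fiber, and let $\gamma:\PP^1\to Y^\circ$ be a general free curve. Then $\gamma(tz)$ lifts to a continuous map $S^1\times[0,\infty]\to V$ which is constant for $t=0$.
\end{lemma}

\begin{proof}
Away from a finite set $\Sigma$, the pullback of $V$ to $\PP^1$ is a topological fiber bundle with connected fiber. By generality $0,\infty\notin\Sigma$. Choose sections over small discs around $\Sigma\cup\{0\}$, and extend them along a tree of arcs joining these discs. The real blow-up of $\PP^1$ at $\infty$ deformation retracts onto this union, so the section extends to it.
\end{proof}

\section{Breaking free curves}

By Theorem \ref{known}(1), there is an $\eta\in(0,a)$ such that none of the thresholds considered there lies in $(a-\eta,a)$. Let $W_{bad}\subsetneq W$ be a closed set containing the exceptional locus of $W\to X$ and the subset from Theorem \ref{known}(2).

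Given a map $R:\PP^1\to W$ and an effective divisor $A$ on $\PP^1$, let $\mathcal K_m(R,A)$ be the scheme of pairs $(\phi,f)$. Here $\phi$ is a polynomial of degree $m$, and $f:\PP^1\to W$ agrees with $R\circ\phi$ on $\phi^*A$. Call an irreducible component \emph{distinguished} if it contains all the pairs $(\phi,R\circ\phi)$.

In the graph space, take the closures of the images of the distinguished components. Let $\Nod_m(R,A)\subset W$ be the Zariski closure of the set of points at which a member of one of these closures has a bubble attached to a nonconstant main component.

\begin{proposition}\label{nodes}
Suppose that $R(\PP^1)\not\subset W_{bad}$ and
\[-K_W\cdot R>(a-\eta)L\cdot R+(n+1)^2(\deg A+1).\]
Then $R(\PP^1)\subset\Nod_m(R,A)$ for some $m$.
\end{proposition}

\begin{proof}
Set $A'=A+[\infty]$ and $b=\deg A'$. We prove the conclusion under a more flexible hypothesis, by induction on $\ell$. Let $\cY$ be a resolution of a subvariety of $\PP^1\times W$, of relative dimension $\ell$ over $\PP^1$. Suppose the graph of $R$ lifts to a section $\sigma$ of $\cY$ which meets the locus where the resolution is an isomorphism, and that
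\begin{equation}\label{hyp}
\deg N_\sigma>(a-\eta)L\cdot R+(\ell+1)^2b.
\end{equation}
We keep the assumptions that $R$ is nonconstant and not contained in $W_{bad}$. The case $\ell=0$ is vacuous.

\textbf{Step 1:} Let $T$ be an irreducible component through $\sigma$ of the space of sections which agree with $\sigma$ on $A'$. Then $\dim T\geq\deg N_\sigma+\ell-\ell b$.

Suppose $T$ sweeps out a proper subvariety of $\cY$. On a resolution of this subvariety, a very general member of $T$ has normal degree at least $\deg N_\sigma-\ell b$. So the inductive hypothesis applies to the corresponding map $R_1$. We have $\mathcal K_m(R_1,A)=\mathcal K_m(R,A)$. Since $R_1$ is very general, each component distinguished for $R_1$ is distinguished for $R$. Thus $R_1(\PP^1)\subset\Nod_m(R,A)$ for some $m$. By countability, one value of $m$ works for all members of $T$, including $R$.

We may therefore assume that $T$ is dominant. Then $N_{\sigma_u}(-A')$ is globally generated for $u$ in a smooth dense open subset $V\subset T$.

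\textbf{Step 2:} The evaluation map $V\times\PP^1\to\cY$ is smooth over $\PP^1\setminus A'$. It factors through the normalization of $\cY$ in the algebraic closure of $\CC(\cY)$ in $\CC(V\times\PP^1)$. Let $\cY^\circ$ be the image of $V\times(\PP^1\setminus A')$ in this normalization. Then $\cY^\circ$ is \'etale over $\cY$, and the map onto $\cY^\circ$ is smooth with irreducible general fiber.

Choose a smooth projective compactification $\cY'$ of $\cY^\circ$ which maps to $\cY$ and has SNC boundary. Let $\mathcal D$ be the horizontal part of the boundary. General members of $V$ lift to a family of sections $\sigma'$ of $\cY'$ which meet $\mathcal D$ only over $A'$. The logarithmic differential
\[(T_uV\otimes\OO)\oplus T_{\PP^1}(-A'_{red})\longrightarrow\sigma'^*T_{\cY'}(-\log\mathcal D)\]
is generically surjective, and the image of the first summand has rank $\ell$. By \eqref{gg} and \eqref{hyp},
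\[-(K_{\cY'/\PP^1}+\mathcal D)\cdot\sigma'\ \geq\ \dim V-\ell-b\ >\ (a-\eta)L\cdot R.\]

\textbf{Step 3:} Let $(Y',D')$ be the fiber of $(\cY',\mathcal D)$ over a very general point $w_0$. Let $\tau$ be the least $t\geq0$ for which $K_{Y'}+\frac12D'+tL$ is pseudo-effective. Since $L$ is semiample, Theorem \ref{known}(3) shows that $K_{\cY'/\PP^1}+\frac12\mathcal D+tL$ is $\QQ$-effective for all rational $t>\tau$. Intersecting with $\sigma'$ gives $\tau>a-\eta$, and hence $\tau\geq a$.

On the other hand, $Y'$ is generically finite over a subvariety of $W$ containing the point $R(w_0)\notin W_{bad}$. So $K_{Y'}+aL$ is pseudo-effective. By Lemma \ref{avoid}, there is a free rational curve in $Y'\setminus D'$.

Move $w_0$ to $0$. By Lemma \ref{lifting}, Proposition \ref{wall} applies to the image in $\cY_0$ of a general deformation of this curve. Consider the scheme of pairs $(\phi,f)$ with $f:\PP^1\to\cY$, $\pi\circ f=\phi$, and $f=\sigma\circ\phi$ on $\phi^*A$. It is smooth along the irreducible set $\{(\phi,\sigma_u\circ\phi)\mid u\in V\}$, because $\phi^*(N_{\sigma_u}(-A))$ is globally generated. So the family from Proposition \ref{wall} maps into a distinguished component of $\mathcal K_m(R,A)$.

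The attaching points of its bubbles are dense in $\cY_{w_0}$. For large $m$, both the bubbles and the main components have positive $L$-degree. Thus $R(w_0)\in\Nod_m(R,A)$. One value of $m$ works for infinitely many $w_0$, which finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose $\epsilon$ and $k_1$ so that
\[(4+8(n+1)^2)\epsilon<\eta/2\qquad\text{and}\qquad k_1>2(n+1)^2/\eta.\]
Let $k_2$ be given by Proposition \ref{covers}.

Consider the pairs $(R,A)$ which satisfy the hypotheses of Proposition \ref{nodes}, with $R$ free, $L\cdot R\leq k_2$ and $\deg A\leq8\epsilon k_2$. They form a scheme of finite type. For each $m$ the condition $R(\PP^1)\subset\Nod_m(R,A)$ is constructible, since components, images and closures vary constructibly in families. A countable constructible cover of a complex variety has a finite subcover. So there is an $m_0$ such that every such pair satisfies the condition for some $m'\leq m_0$.

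Now let $M$ be a free component with $d\geq m_0k_2$ and $(K_W+aL)\cdot C\leq\epsilon d$. It suffices to show that $M$ breaks. Take $m\geq m_0$, $k$ and $V_0$ from Proposition \ref{covers}, and let $R\in V_0$ be general. The tangent space $T_RV_0$ generates a subsheaf $E\subset R^*T_W$ of full rank. By \eqref{gg},
\[(a-4\epsilon)k\leq\deg E\leq-K_W\cdot R\leq ak.\]
Let $A_0$ be the divisor of the determinant of this inclusion, and set $A=2A_0$. Then $\deg A\leq8\epsilon k$, so $(R,A)$ is one of the pairs above. Choose $m'\leq m_0$ with $R(\PP^1)\subset\Nod_{m'}(R,A)$.

We claim that every distinguished component of $\mathcal K_{m'}(R,A)$ consists of limits of $M$. The maps $R_1\circ\phi$, with $R_1\in V_0$ and $\deg\phi=m'$, form a dominant family of limits. Let $\phi_0$ be general, and let $(\phi_\kappa,f_\kappa)$ be a holomorphic family in $\mathcal K_{m'}(R,A)$ through $(\phi_0,R\circ\phi_0)$. We check the hypothesis of Proposition \ref{saturate} using Tougeron's implicit function argument.

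Near a given point of $\PP^1$, choose an $n$-parameter subfamily $R_v$ of $V_0$ whose derivatives generate $E$. In a chart, let $J(w)=\partial_vR_v(w)|_{v=0}$ and $\delta=\det J$, so that $\delta$ is a local equation for $A_0$. Putting $w=\phi_\kappa(z)$, we can write
\[f_\kappa(z)-R(w)=\delta^2h(z,\kappa),\qquad R_{\delta y}(w)-R(w)=\delta Jy+\delta^2Q(w,y),\]
where $h(z,0)=0$ and $Q$ vanishes to second order in $y$. The equation
\[y+\operatorname{adj}(J)\,Q=\operatorname{adj}(J)\,h\]
has a holomorphic solution $y(z,\kappa)$ which vanishes at $\kappa=0$. It gives $f_\kappa(z)=R_{\delta y}(\phi_\kappa(z))$. So $f_\kappa$ is a limit for small $\kappa$, and the claim follows because limits form a closed set.

By ($*$), the curve $R(\PP^1)$ lies in the closure of the set of attaching points considered in Proposition \ref{criterion}. Since $V_0$ is dominant, that set is dense. Thus $M$ breaks.\qed

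\subsection{First applications}

\begin{proof}[Proof of Theorem \ref{fanotype}]
We realize a vector bundle over $W$ as an open subset of a canonical Fano variety. The spectrum $\overline W$ of the Cox ring is factorial and klt \cite{GOST}, and hence canonical. It carries an action of the torus $T$ with character group $\operatorname{Pic}W$. Choose a basis $L_i$ of $\operatorname{Pic}W$ consisting of ample classes. Choose large integers $k_i$ such that $\chi=-K_W+\sum k_iL_i$ is ample and lies in no proper subspace spanned by the weights of $T$ on $\overline W\times\prod\mathbb A^{k_i}$. Here $T$ acts on $\mathbb A^{k_i}$ through $L_i$.

The GIT quotient $X$ for $\chi$ is a projective geometric quotient. It contains the total space $E$ of $\bigoplus L_i^{\oplus k_i}$, with complement of codimension at least $2$. So $-K_X=\chi$ is ample. The stabilizers of stable points have order bounded independently of the $k_i$, and each nontrivial element acts nontrivially on some $\mathbb A^{k_i}$. For large $k_i$ its age is therefore at least $1$. Applying the Reid--Tai criterion after an equivariant resolution of $\overline W$, we see that $X$ is canonical.

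Let $W'\to X$ be a resolution which is an isomorphism over $E$ and in which the complement of $E$ is a divisor. Let $L$ be the pullback of $-K_X$. Then $a(W',L)=1$, and $K_{W'}+L$ has degree $0$ on curves in $E$. Each free component on $W$ lifts to a free component on $E$, which breaks in $W'$ once its degree is large. Both free pieces have degree $0$ on the boundary divisors, so general deformations of the broken curve lie in $E$. They project to unions of two free curves in $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
For $r\in\cR$ put $e(r)=(K_W+aL)\cdot r\geq0$. These numbers have bounded denominator. By Theorem \ref{main}, the submonoid $\cR_0=\{e=0\}$ is finitely generated. Moreover, every element of $\cR$ is a sum $r_0+r_1$ with $r_0\in\cR_0$ and $L\cdot r_1=O(e(r_1))$. By Lemma \ref{avoid}, $\cR_0\ne0$. Its Hilbert function is eventually a quasi-polynomial, of some degree $t$.

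The Galois action on $\cR_0$ factors through a finite group, so $\cR_0$ alone gives the lower bound. By B\'ezout, the number of elements of $\cR$ of degree at most $j$ is at most exponential in $j$. So $\sum_{r_1}q^{-e(r_1)}$ converges for large $q$. Since $\dim M=n+aL\cdot C-e(r_1)$, the upper bound follows.
\end{proof}

\section{Sections of Fano fibrations}

Let $\pi:\cX\to B$ be a Fano fibration, defined over a countable algebraically closed field $k_0$. Fix a point $x\in\cX$ which is generic over $k_0$, and put $b=\pi(x)$ and $X=\cX_b$. Then $X$ is rationally connected and simply connected. Let $G=\operatorname{Aut}(\CC/k_0(x))$, and let $G_0\subset G$ be the subgroup which fixes the algebraic closure of $k_0(b)$.

Let $\cR$ be the monoid of Section \ref{monoid} for $(X,x)$. Let $\cS$ be the set of irreducible components of the space of free sections through $x$. Gluing at $x$ makes $\cS$ a set with an action of $\cR$, compatible with the action of $G$. The orbits of $G$ on $\cS$ coincide with those of $G_0$, and they are the free components of $\Sec(\cX/B)$. The fixed elements are the Manin components. We say that $r$ \emph{divides} $\sigma$ if $\sigma=\sigma'+r$ for some $\sigma'$.

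\subsection{Finite generation}

\begin{proof}[Proof of Theorem \ref{sections}]
As in \cite{GHS}, we reduce to the base $\PP^1$ by Weil restriction. A very general divisor $D$ of degree $g+1$ defines a morphism $\psi:B\to\PP^1$. The Weil restriction of $\cX^{sm}$ along $\psi$ is smooth and quasi-projective. Its general fiber is a product of fibers of $\pi$. Compactify it to a Fano fibration $\mathcal W\to\PP^1$ by adding a vertical divisor. Then $\Sec(\cX/B)$ is open in $\Sec(\mathcal W/\PP^1)$. A normal bundle $N$ becomes $\psi_*N$, which is globally generated exactly when $H^1(N(-D))=0$.

For suitable $k$, the system $|-kK|$ defines a birational morphism on the generic fiber. After blowing up in special fibers, we obtain a smooth variety $W$ with a morphism to $\PP^N\times\PP^1$ which is birational onto its image. Let $L$ be the pullback of $\OO(1,j)$ with $j\gg0$. Then $K_W+\frac1kL$ is equivalent to an effective vertical divisor. So $a(W,L)=1/k$, and this divisor has bounded degree on sections.

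By Theorem \ref{main}, all but finitely many free components of sections break on $W$. The pieces are a section and a free vertical curve, which we may move into a general fiber. The section has degree $0$ on the boundary of $\mathcal W$, so a general deformation gives a free section of $\cX$. The vertical curve gives free curves in finitely many general fibers of $\pi$. Smoothing all but one of the nodes proves the first statement.

Theorem \ref{main}, applied to $(X,-K_X)$, shows that $\cR$ is finitely generated. We have just shown that $\cS$ is finitely generated over $\cR$. The polynomial bound follows.
\end{proof}

\subsection{Stabilization}
The connectedness argument in the next lemma is in the spirit of \cite{Kol15}.

\begin{lemma}\label{cofinal}
Suppose that $\rho\in\cR$ is fixed by $G$ and has positive degree on every nonzero effective divisor of $X$.
\begin{enumerate}
\item There is a multiple $\rho'$ of $\rho$ such that $\sigma+\rho'$ is fixed by $G$ for all $\sigma\in\cS$.
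\item Every $r\in\cR$ divides a multiple of $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curves of type $k\rho$ through a general point $y$ sweep out an irreducible subvariety. It increases with $k$, so for large $k$ it equals a fixed subvariety $Y(y)$. For general $y'\in Y(y)$, gluing gives $Y(y')\subset Y(y)$, and equality holds by dimension. So $y\mapsto Y(y)$ is a rational map which contracts general curves of type $k\rho$. These curves avoid its indeterminacy locus and meet every divisor, so the map is constant. Hence general curves of type $k\rho$ are very free.

Put $\rho'=(k+1)\rho$. Let $V$ be the irreducible variety of very free maps of type $\rho'$ with $f(\infty)=x$. Evaluation at $0$ is a smooth map $V\to X$. Factor it through a finite normal cover $X'\to X$ so that $V\to X'$ has irreducible general fiber. The image $X^\circ\subset X'$ of $V$ is \'etale over $X$.

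Consider the unions $C_1\cup C_2$, where $C_1\ni x$ is very free of type $k\rho$, and $C_2$ has type $\rho$ and carries the marked point $0$. The space of stable maps is smooth at these curves, and evaluation at $0$ is smooth on this boundary divisor. So $C_2$ lifts to $X^\circ$.

The curves $C_2$ through a general node $y$ form an irreducible family. So the point of $X'$ over the node depends only on $(C_1,y)$, and it dominates $X'$ as $(C_1,y)$ varies. Therefore a general curve of type $\rho$ through $y$ lifts to $X^\circ$ through \emph{every} point above $y$. Its whole preimage then lies in $X^\circ$. Since this curve meets every divisor, $X'\setminus X^\circ$ has codimension at least $2$. By purity of the branch locus and simple connectedness, $X'=X$.

For (1), let $M$ be the component underlying $\sigma$. The pairs $(s,f)\in M\times V$ with $s(b)=f(0)$ have a unique component dominating $M$. Gluing and smoothing these pairs gives a $G_0$-fixed element in the orbit of $\sigma+\rho'$.

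For (2), let $\gamma\subset X^\circ$ be a general member of the component underlying $r$. Apply Lemma \ref{lifting} and Proposition \ref{wall} with $\cY=X\times\PP^1$ and $A=0$. A degree $m$ cover of a curve of type $\rho'$ has type $m\rho'$. It degenerates to the union of a deformation of $\gamma$ and a second curve, meeting at a very general point. So a conjugate of $r$ divides $m\rho'$. Since $m\rho'$ is fixed, $r$ divides it as well.
\end{proof}

Fix a finite $G$-stable set of generators $r_i$ of $\cR$, and put $\rho_0=\sum r_i$. The effective cone of $X$ is generated by finitely many divisors \cite{BCHM}, and some very free curve has positive degree on all of them. So Lemma \ref{cofinal} applies to $\rho_0$. Write $\mathcal M(\alpha)$ for the set of Manin components of class $\alpha$.

\begin{proposition}\label{stable}
For $j\gg0$, every $\alpha\in\alpha_0+j[\rho_0]+\Nef_1(\cX_\eta)$ and every $r\in\cR$, adding $r$ gives a bijection $\mathcal M(\alpha)\to\mathcal M(\alpha+[r])$.
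\end{proposition}

\begin{proof}
Fix $N$. We first show that for large $j$, all Manin components in this range are divisible by $N\rho_0$. Otherwise, choose counterexamples $\sigma_j$ with $j\to\infty$. After passing to a subsequence, the largest multiple of each $r_i$ dividing $\sigma_j$ either stays bounded or tends to infinity. Let $I$ be the set of indices of the second kind. Since the $\sigma_j$ are fixed by $G$, so is $\rho=\sum_{i\in I}r_i$.

Suppose $\rho$ has degree $0$ on a nonzero effective divisor of $X$. Summing conjugates, we obtain a horizontal effective divisor $H$ on $\cX$ with $H\cdot\rho=0$. Finite generation of $\cS$ shows that $H\cdot\sigma_j$ is bounded. But $H\cdot\sigma_j\geq H\cdot\alpha_0+jH\cdot\rho_0$, which is a contradiction. So Lemma \ref{cofinal} applies to $\rho$, and $N\rho_0$ divides some multiple $N'\rho$.

Regard $\QQ[\cS]$ as a finite module over $\QQ[\cR]$, and let $Q$ be its quotient by the span of $N'\rho+\cS$. Every associated prime of $Q$ contains some $r_i$ with $i\in I$. By primary decomposition, an element which is divisible by a large multiple of each such $r_i$ vanishes in $Q$. So $N'\rho$ divides $\sigma_j$ for large $j$, again a contradiction.

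Now choose $N$ so large that all elements of $N\rho_0+\cS$ are fixed by $G$, and that the kernels of the powers of $\rho_0$ on $\QQ[\cS]$ have stabilized by the $N$th power. Then adding $r_i$ is injective on $N\rho_0+\cS$. Choose $j$ so that all Manin components in our range are divisible by $(N+1)\rho_0$. Each of them is then the sum of $r_i$ and a fixed element. This proves the statement for the generators, and hence for all $r$.
\end{proof}

\subsection{Homotopy classes}
Let $\cS^+$ be the set obtained from $\cS$ by making the action of $\cR$ invertible. By Lemma \ref{cofinal}(1), conjugate elements of $\cS$ have the same image in $\cS^+$, and conjugate elements of $\cR$ act on it in the same way. So each free section has a class in $\cS^+$, and each free curve in a smooth fiber acts on $\cS^+$.

\begin{proposition}\label{homotopy}
Two free sections $s_0,s_1$ which are homotopic as continuous sections of $\cX^{sm}$ have the same class in $\cS^+$.
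\end{proposition}

The proof adapts the disc replacement method of Du, Guo and Xie \cite{DGX}. We use the parametric form which Hu and Wu \cite[Lemma 3.1]{HW} applied to algebraic equivalence of cycles.

\begin{proof}
\textbf{Step 1:} A \emph{comb} is an arbitrary section with free curves attached in smooth fibers. After attaching enough general very free curves, a comb becomes unobstructed and smooths to a free section \cite{GHS}. Subtracting the added curves, we get a class in $\cS^+$. It does not depend on the choices, as one sees by making two choices at once. It is locally constant in families, and it equals the class of the section plus the classes of the teeth.

\textbf{Step 2:} Choose a smooth homotopy $s_t$ which is holomorphic on a small neighborhood $U$ of the critical values of $\pi$. Identify the bundles $s_t^*T_{\cX/B}$ with a single bundle $E$, holomorphically over $U$. Using a partition of unity, choose fiberwise holomorphic charts $\Phi_t(z,q)$, for small $q\in E_z$. We take them centered at $s_t(z)$, tangent to the identity, and holomorphic in $z$ over $U$.

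The Dolbeault operators $D_0,D_1$ of the two normal bundles are surjective. So $(1-\tau)D_0+\tau D_1$ is surjective for $\tau$ outside a discrete subset of $\CC$. Following a path in $\CC$, we get operators $D_t$ with a continuous family of right inverses $Q_t:L^4\to C^0$.

The section $\Phi_t(z,v(z))$ is holomorphic when
\begin{equation}\label{dbar}
D_tv+A_t(z,v)=0,
\end{equation}
where $A_t=(\partial_q\Phi_t)^{-1}\bar\partial_z\Phi_t$ in a $D_t$-holomorphic frame. The term $A_t$ is holomorphic in $q$ and vanishes over $U$. It is $O(|q|^2)$ for $t=0,1$.

\textbf{Step 3:} We make $A_t$ vanish on most of $B$. On a smooth fiber, every $1$-jet is realized by a rational curve which is as free as we wish \cite[IV.3]{Kol}. So, locally in $(y,\nu)$, there are holomorphic families $R(w;y,\nu)$ of free vertical curves with value $y$ and derivative $\nu$ at $w=0$.

Fix a small $\theta>0$. On a coordinate disc $|\zeta|\leq h\leq\theta$ outside $U$, use fiber coordinates and a $D_t$-holomorphic frame to expand
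\[\Phi_t=y_0(q)+y_1(q)\zeta+\nu(q)\bar\zeta+O(h^2).\]
For $0\leq\lambda\leq1$, define a point of the fiber over $\zeta$ by
\[\Psi_\lambda(\zeta,q)=R\big(\lambda h^2/\zeta;\ y_0(q)+y_1(q)\zeta,\ \nu(q)\big).\]
This is holomorphic in $(\zeta,q)$. On the collar $(1-\theta)h\leq|\zeta|\leq h$ we have $\Psi_1-\Phi_t=O(\theta h)$.

To \emph{switch on} the disc, replace $\Phi_t$ by $\Psi_1$ inside the collar, and interpolate across the collar with a cutoff function. We may then set $A_t=0$ inside, and $A_t$ is bounded on the collar independently of $\theta$.

A disc can be switched off continuously. First widen the collar to $h/2\leq|\zeta|\leq h$, then let $\lambda$ decrease to $0$, and finally interpolate linearly back to $\Phi_t$. Throughout this process $A_t$ stays bounded independently of $\theta$ and varies continuously in $L^4$.

\textbf{Step 4:} By compactness, we can divide $[0,1]$ into finitely many intervals on each of which finitely many charts, frames and families $R$ suffice, for $|q|\leq2\epsilon$ with $\epsilon$ small. Cover $B\setminus U$, up to area $\theta$, by finitely many disjoint discs of radius at most $\theta$.

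At $t=0$, switch the discs on one at a time. Then let $t$ increase. At each division point, change the choices one disc at a time, by switching the disc off and on again. At $t=1$, switch all the discs off one at a time.

At every stage $A_t$ is bounded, and it is either $0$ or $O(|q|^2)$ outside a set of area $O(\theta)$. If we choose first $\epsilon$ and then $\theta$ small, the map $v\mapsto-Q_tA_t(\cdot,v)$ is a contraction of the ball $\|v\|\leq\epsilon$. Its fixed points solve \eqref{dbar} and vary continuously. They give holomorphic sections which start at $s_0$ and end at $s_1$.

These sections vary continuously except when some $\lambda$ reaches $0$. At such a moment $v$ is holomorphic near the center of the disc. So the sections converge to the section at $\lambda=0$ with a curve from the family $R$ attached. By Step 1, the class of the section minus the classes of the families in use is constant. No family is in use at either end.
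\end{proof}

\begin{proof}[Proof of Theorem \ref{gmc}]
Take $\beta_0=j[\rho_0]$ as in Proposition \ref{stable}. If two elements of $\mathcal M(\alpha)$ are homotopic, then by Proposition \ref{homotopy} they become equal after adding some $r\in\cR$. So they are equal by Proposition \ref{stable}. This proves injectivity.

Two continuous sections of $\cX^{sm}$ with the same degrees on vertical divisors meet the same components of the singular fibers. After a homotopy they agree near these fibers. Since $X$ is simply connected, we can then make them agree outside a disc. So they differ by an element of $\pi_2(X)=H_2(X,\mathbb Z)$. By Theorem \ref{known}(5) and the smoothing of combs, every element of this group is a difference of classes from $\cR$.

Now suppose that a continuous section $s$ has class $\alpha$. Then $\alpha+[r]=\alpha_0+[r']$ for some $r,r'\in\cR$. After adding the same element to $r$ and $r'$, this class contains a Manin component, by the smoothing of combs and Lemma \ref{cofinal}(1). Proposition \ref{stable} then gives an element $\sigma\in\mathcal M(\alpha)$. The same comparison shows that $|\mathcal M(\alpha)|$ does not depend on $\alpha$.

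Finally, write the homotopy class of $s$ as $\sigma+r_+-r_-$ with $r_\pm\in\cR$. By Proposition \ref{stable}, we have $\sigma+r_+=\sigma'+r_-$ for some $\sigma'\in\mathcal M(\alpha)$. Then $\sigma'$ is homotopic to $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{constant}]
Since $X$ is simply connected, the homotopy classes of maps $B\to X$ are the elements of $H_2(X,\mathbb Z)$. The numerically trivial classes form the torsion subgroup, whose order is $|\mathrm{Br}(X)|$. Apply Theorem \ref{gmc} to $X\times B$.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon, and J. McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem[BLRT22]{BLRT} R. Beheshti, B. Lehmann, E. Riedl, and S. Tanimoto. Moduli spaces of rational curves on Fano threefolds. \emph{Adv. Math.} 408 (2022).

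\bibitem[DGX26]{DGX} Y.-H. Du, B. Guo, and S.-Y. Xie. Algebraic approximation and Oka maps for rationally connected fibrations. arXiv:2609.11883.

\bibitem[For17]{For} F. Forstneri\v c. \emph{Stein manifolds and holomorphic mappings}. Second edition, Springer, 2017.

\bibitem[Fuj14]{Fuj} O. Fujino. Notes on the weak positivity theorems. arXiv:1406.1834.

\bibitem[GHS03]{GHS} T. Graber, J. Harris, and J. Starr. Families of rationally connected varieties. \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem[Giv96]{Giv} A. Givental. Equivariant Gromov--Witten invariants. \emph{Int. Math. Res. Not.} (1996).

\bibitem[GOST15]{GOST} Y. Gongyo, S. Okawa, A. Sannai, and S. Takagi. Characterization of varieties of Fano type via singularities of Cox rings. \emph{J. Algebraic Geom.} 24 (2015).

\bibitem[HJ17]{HJ} C. Hacon and C. Jiang. On Fujita invariants of subvarieties of a uniruled variety. \emph{Algebr. Geom.} 4 (2017).

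\bibitem[HL20]{HL} J. Han and Z. Li. On Fujita's conjecture for pseudo-effective thresholds. \emph{Math. Res. Lett.} 27 (2020).

\bibitem[HW26]{HW} W. Hu and P. Wu. One-cycles on rationally connected varieties. arXiv:2612.01264.

\bibitem[JLR26]{JLR} E. Jovinelly, B. Lehmann, and E. Riedl. Finding large families of rational curves through bend-and-break. arXiv:2608.27696.

\bibitem[Kod62]{Kod} K. Kodaira. A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds. \emph{Ann. of Math.} 75 (1962).

\bibitem[Kol96]{Kol} J. Koll\'ar. \emph{Rational curves on algebraic varieties}. Springer, 1996.

\bibitem[Kol15]{Kol15} J. Koll\'ar. The Lefschetz property for families of curves. \emph{Contemp. Math.} 654 (2015).

\bibitem[LRT26]{LRT} B. Lehmann, E. Riedl, and S. Tanimoto. Non-free sections of Fano fibrations. \emph{Mem. Amer. Math. Soc.} 319 (2026).

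\bibitem[LT19a]{LT19} B. Lehmann and S. Tanimoto. Geometric Manin's conjecture and rational curves. \emph{Compos. Math.} 155 (2019).

\bibitem[LT19b]{LT1} B. Lehmann and S. Tanimoto. Classifying sections of del Pezzo fibrations, I. arXiv:1912.04369.

\bibitem[LT21]{LT2} B. Lehmann and S. Tanimoto. Classifying sections of del Pezzo fibrations, II. arXiv:2107.04723.

\bibitem[Tan21]{Tan} S. Tanimoto. An introduction to Geometric Manin's conjecture. arXiv:2110.06660.

\bibitem[Tes09]{Tes} D. Testa. The irreducibility of the spaces of rational curves on del Pezzo surfaces. \emph{J. Algebraic Geom.} 18 (2009).

\bibitem[Xu26]{Xu} Z. Xu. Free rational curves on singular Fano varieties. arXiv:2611.30137.

\end{thebibliography}
\end{document}
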